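\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{construction}[theorem]{Construction}

\begin{document}

\title{Lindner's conjecture for every block size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A theorem of Bryant and Horsley, conjectured by Lindner, states that every linear triple system on $u$ points extends to a Steiner triple system of each admissible order $v\ge 2u+1$. We extend it in two directions. First we prove that for every $k$ and every sufficiently large admissible $v$, each linear $k$-uniform hypergraph on at most $(v-1)/(k-1)$ points extends to a Steiner system $S(2,k,v)$. This bound is exact. It solves the Doyen--Wilson problem on subsystems for every block size, up to finitely many orders.

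Next we show that for partial Steiner systems of arbitrary strength $t$, the optimal ratio of $v$ to $u$ is asymptotically $k-t+1$. For large orders we also obtain the exact bounds for embedding mutually orthogonal partial Latin squares and for subsystems of Steiner quadruple systems.
\end{abstract}

\section{Introduction}

For $k>t\ge2$, a Steiner system $S(t,k,v)$ is a family of $k$-subsets (blocks) of a $v$-element set such that every $t$-subset lies in exactly one block. If every $t$-subset lies in at most one block, the family is a \emph{partial $(t,k)$-system}. Thus the partial $(2,k)$-systems are the linear $k$-uniform hypergraphs. An $S(t,k,v)$ can exist only if $\binom{k-i}{t-i}$ divides $\binom{v-i}{t-i}$ for all $0\le i<t$, and such a $v$ is called \emph{admissible}. For large $v$ this condition is sufficient, by Wilson \cite{Wilson} for $t=2$ and by Keevash \cite{K1} in general; see also \cite{GKLO}.

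Doyen \cite{Doyen} constructed Steiner triple systems without nontrivial subsystems. Bl\'azsik and Nagy \cite{BN} studied this phenomenon through a closure operator on linear triple systems, and asked for extensions to larger blocks. They also pointed to two embedding questions for linear hypergraphs: embedding in a finite projective plane, and embedding in a small Steiner system. It was shown very recently that an embedding of the first kind always exists \cite{EEW}. This paper deals with the second question, and with it the extreme opposite to Doyen's theorem: how large a subsystem can be.

\begin{defn}[Embedding and leave]
A partial $(t,k)$-system on $U$ \emph{embeds} in a Steiner system on $V\supseteq U$ if each of its blocks is a block of that system. If it is itself a Steiner system, it is then called a \emph{subsystem}. Its \emph{leave} in $V$ is the $t$-graph formed by the $t$-subsets of $V$ which lie in none of its blocks.
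\end{defn}

There are two classical extremal problems about these notions.

\begin{problem}[Embedding]\label{P1}
How large must an admissible $v$ be, in terms of $u$, so that every partial $(t,k)$-system on $u$ points embeds in an $S(t,k,v)$?
\end{problem}

For triple systems, Treash \cite{Treash} found an embedding of exponential order and Lindner \cite{Lindner} one of order $6u+3$. Andersen, Hilton and Mendelsohn \cite{AHM} reached $v\ge4u+1$. Lindner conjectured that $v\ge 2u+1$ suffices, and this was proved by Bryant and Horsley \cite{BH}.

For $t=2$ and larger blocks, Ganter \cite{Ganter} showed that a finite embedding exists. The minimum degree theorems of \cite{GKLO,K1} give $v=O(u)$ for all $t$ and $k$, and Nenadov, Sudakov and Wagner \cite{NSW} obtained smaller embeddings for linear hypergraphs with few blocks. The minimum degree threshold for $K_k$-decompositions is at least $k/(k+1)$, so for $t=2$ a minimum degree argument cannot go below $v\approx(k+1)u$. As far as we know, the answer to Problem \ref{P1} was not known for any $(t,k)\ne(2,3)$.

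\begin{problem}[Subsystems]\label{P2}
For which $u$ and $v$ does an $S(t,k,u)$ embed in an $S(t,k,v)$?
\end{problem}

For $t=2$ and $v>u$, the condition $v\ge(k-1)u+1$ is necessary. For admissible $v$ it is sufficient when $k=3$, by Doyen and Wilson \cite{DW}, and when $k=4$, see Rees and Stinson \cite{RS}. For general $k$, Dukes, Lamken and Ling \cite{DLL} proved that $v>(k-1+\varepsilon)u$ suffices for large orders. For quadruple systems $S(3,4,v)$ the necessary condition is $v\ge2u$, and Granville and Hartman \cite{GH} showed that $v\ge12.54u$ suffices for large $u$.

We solve both problems for $t=2$ and every block size, apart from finitely many orders.

\begin{theorem}\label{main}
For every $k\ge3$ there is a $v_0$ such that, for each admissible $v\ge v_0$, every linear $k$-uniform hypergraph on at most $(v-1)/(k-1)$ points embeds in an $S(2,k,v)$.
\end{theorem}

The bound is attained by complete systems.

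\begin{cor}\label{dw}
Let $v\ge v_0$ be admissible and let $u<v$. An $S(2,k,u)$ embeds in an $S(2,k,v)$ if and only if $v\ge(k-1)u+1$.
\end{cor}

For arbitrary strength we determine the answer asymptotically.

\begin{theorem}\label{allt}
For all $k>t\ge2$ there is a $\delta>0$ such that, for each sufficiently large admissible $v$, every partial $(t,k)$-system on at most
\[
\frac{v}{k-t+1}-v^{1-\delta}
\]
points embeds in an $S(t,k,v)$. The constant $k-t+1$ is best possible.
\end{theorem}

The method gives exact results in two further settings. The first extends Evans's theorem \cite{Evans} from one Latin square to any fixed number of orthogonal ones.

\begin{theorem}\label{mols}
For every $r\ge1$ there is an $N_0$ such that any $r$ mutually orthogonal partial Latin squares of order $n$ embed in $r$ mutually orthogonal Latin squares of each order $N\ge\max\{N_0,(r+1)n\}$. The bound $(r+1)n$ is best possible.
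\end{theorem}

\begin{theorem}\label{sqs}
Let $v$ be a sufficiently large admissible order and let $u<v$. An $S(3,4,u)$ embeds in an $S(3,4,v)$ if and only if $v\ge2u$.
\end{theorem}

The proofs rely on Keevash's decomposition theorems. The version which turns a fractional decomposition into an exact one needs every clique to carry substantial weight, and at the extremal order this can be impossible. Blocks of one kind may be forced to be very rare, while their degrees are still prescribed exactly. In that case we construct the rare blocks first, in such a way that the rest can be completed with the remaining kinds.

Section 2 states the tools and proves Theorem \ref{allt}. Section 3 proves Theorem \ref{main}. Section 4 treats Latin squares and quadruple systems and closes with open problems.

\section{Embedding systems of arbitrary strength}

We first state the two forms of Keevash's theorem that we use. A \emph{decomposition} of a $t$-graph is a partition of its edges into $k$-cliques. A \emph{fractional decomposition} is a nonnegative weighting of the $k$-cliques which puts total weight $1$ on each edge.

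A $t$-graph is \emph{divisible} if, for $0\le i<t$, the number of edges through each $i$-set is a multiple of $\binom{k-i}{t-i}$. The leave of a partial system in a set of admissible size is divisible. A $k$-partite graph is \emph{balanced} if each vertex has equally many neighbours in all parts other than its own. A \emph{common neighbour} of some $(t-1)$-sets is a vertex which extends each of them to an edge.

\begin{theorem}[Keevash {\cite[Theorem 1.10]{K1}, \cite[Section 7]{K2}}]\label{Kfrac}
For all $k>t\ge2$ there are $h$, $n_0$ and $0<\delta_0<1$ such that the following holds for $n\ge n_0$. Let $G$ be a $t$-graph satisfying one of these conditions.
\begin{enumerate}[(a)]
\item $G$ is divisible and has $n$ vertices, and any $h$ sets of size $t-1$ have at least $n^{1-\delta_0}$ common neighbours.
\item $t=2$, $G$ is a balanced $k$-partite graph with parts of size $n$, and any $h$ vertices outside a part have at least $n^{1-\delta_0}$ common neighbours in that part.
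\end{enumerate}
If $G$ has a fractional decomposition in which every $k$-clique has weight between $n^{t-k-\delta_0}$ and $n^{t-k+\delta_0}$, then $G$ has a decomposition.
\end{theorem}

The condition on the weights implies Keevash's regularity hypothesis. The condition on common neighbours implies his extendability hypothesis, by embedding one vertex at a time and adjusting $h$ and $\delta_0$.

For the second form, let $H$ be a $t$-graph whose vertex set is split into classes $P_1,\dots,P_p$, and let $V_1,\dots,V_p$ be disjoint sets. The \emph{profile} of a set lists the sizes of its intersections with the $P_i$, or with the $V_i$. A $t$-subset of $\bigcup V_i$ is \emph{allowed} if it has the profile of an edge of $H$. The \emph{degree vector} of a set $Y$ in a $t$-graph lists, for each profile, the number of edges of that profile containing $Y$.

A $t$-graph $G$ of allowed sets is \emph{$H$-divisible} if the degree vector of every set $Y$, including the empty set, is an integer combination of the degree vectors in $H$ of sets with the same profile as $Y$. This is automatic when $|Y|\ge t$.

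\begin{theorem}[Keevash {\cite{K2}, \cite[Section 2]{K3}}]\label{Kpart}
For every such $H$ and every $C\ge1$ there are $\eta>0$ and $n_0$ with the following property. Let $n\ge n_0$ and $n/C\le|V_i|\le n$ for all $i$. Suppose that $G$ is $H$-divisible and that each $(t-1)$-set lies in at most $\eta n$ allowed non-edges of $G$. Then the edges of $G$ can be partitioned into copies of $H$, each of which maps $P_i$ into $V_i$ for all $i$.
\end{theorem}

This is the nearly complete case of Keevash's theorem on typical generalised partite hypergraphs.

From now on $U$ is the point set of the given partial system, $W=V\setminus U$, $u=|U|$ and $w=|W|$. The \emph{trace} of a set is its intersection with $U$, and the \emph{type} of a block is the size of its trace. Constants in $O(\cdot)$ depend only on $k$ and $t$.

The lower bounds all come from a standard count.

\begin{prop}\label{lower}
If an $S(t,k,u)$ embeds in an $S(t,k,v)$ with $v>u$, then $v-t+1\ge(k-t+1)(u-t+2)$.
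\end{prop}

\begin{proof}
Fix $t-2$ points of $U$ and one point of $W$. The blocks through them split the other $v-t+1$ points into sets of size $k-t+1$. Each of these sets contains at most one of the other $u-t+2$ points of $U$, since a block with $t$ points in $U$ belongs to the subsystem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{allt}]
Proposition \ref{lower} and the existence of Steiner systems show that the constant is best possible. Put $D=k-t$ and $\delta=\delta_0/2$. After adding isolated points we may assume that $u=\lfloor v/(D+1)-v^{1-\delta}\rfloor$. Let $G$ be the leave in $V$, let $L=G[U]$, and put
\[
\rho=\frac uw,\qquad \theta=1-D\rho=\frac{v-(D+1)u}{w}\ge v^{-\delta},\qquad \gamma=v^{-3\delta/2}.
\]
Every $t$-set meeting $W$ is an edge, so $G$ satisfies condition (a) of Theorem \ref{Kfrac}. It remains to find the weights.

Give weight $\gamma v^{-D}$ to every $k$-clique with more than $t$ points in $U$. These cliques put total weight $O(\gamma)$ on each edge. A clique whose trace $S$ has size $t-r$, where $0\le r\le t$, will get weight $\varphi(S)/\binom{w-r}{D}$. If $S$ is a $t$-set outside $L$, there is no such clique and we put $\varphi(S)=0$.

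An edge with trace $S$ lies in $\binom{w-r}{D}$ cliques with the same trace, and every other clique through it has a larger trace. All the weights are invariant under permutations of $W$. Hence we can define the real numbers $\varphi(S)$, for $r=0,1,\dots,t$ in turn, so that each edge has total weight exactly $1$. Thus $\varphi(S)=1-O(\gamma)$ for $S\in L$, and for $|S|=t-r$ with $r\ge1$ we have
\begin{equation}\label{rec}
\sum_{i=0}^{\min(r,D)}\frac{\binom{w-r}{D-i}}{\binom{w-r+i}{D}}
\sum_{\substack{S\subseteq S'\subseteq U\\ |S'|=|S|+i}}\varphi(S')=1+O(\gamma).
\end{equation}

Fix $S_0\subseteq U$ of size $t-s$, where $1\le s\le t$. For $0\le r\le s$ let $b_r$ be the mean of $\varphi$ over the $(t-r)$-subsets of $U$ containing $S_0$. Let $\lambda\in[0,1]$ be the proportion of the $t$-subsets of $U$ containing $S_0$ which lie in $L$. Then $b_0=\lambda+O(\gamma)$ and $b_s=\varphi(S_0)$. Averaging \eqref{rec} gives
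\[
\sum_{i=0}^{\min(r,D)}c_{r,i}\,b_{r-i}=1+O(\gamma)\qquad(1\le r\le s),
\]
where $c_{r,0}=1$ and
\[
c_{r,i}=\binom{u-t+r}{i}\frac{\binom{w-r}{D-i}}{\binom{w-r+i}{D}}=\binom Di\rho^i+O(1/v).
\]
This system is unitriangular with bounded coefficients. Up to an error $O(\gamma+1/v)=o(\theta)$, the number $b_s$ is therefore the coefficient of $z^s$ in
\[
\frac{\lambda+z+z^2+\cdots}{(1+\rho z)^D}=\frac{\lambda+(1-\lambda)z}{(1-z)(1+\rho z)^D}.
\]
That coefficient is $\lambda A_s+(1-\lambda)A_{s-1}$, where
\[
A_j=\sum_{i=0}^{j}(-1)^i\binom{D+i-1}{i}\rho^i .
\]
The absolute values of the terms do not increase, as consecutive ones have ratio $\rho(D+i)/(i+1)\le D\rho<1$. Hence $\theta=A_1\le A_j\le A_0=1$ for all $j\ge0$, and so $\theta/2\le\varphi(S_0)\le2$.

Every clique now has weight between $v^{-D-\delta_0}$ and $v^{-D+\delta_0}$. By Theorem \ref{Kfrac}, $G$ has a decomposition.
\end{proof}

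\section{Embedding linear hypergraphs}

Theorem \ref{main} follows by applying the next statement to the leave. Corollary \ref{dw} then follows from Proposition \ref{lower}.

\begin{theorem}\label{graph}
Let $k\ge3$ and let $v$ be sufficiently large. If $G$ is a divisible graph on $v$ vertices, and all its non-edges lie inside a set $U$ of size at most $(v-1)/(k-1)$, then $G$ has a decomposition.
\end{theorem}

The vertices outside $U$ have degree $v-1$, so $k-1$ divides $v-1$. Enlarging $U$, we may assume that
\[
u=\frac{v-1}{k-1},\qquad w=(k-2)u+1 .
\]
Let $L=G[U]$. Write $m$ for the number of edges of $L$ and $d(x)$ for the degree of $x$ in $L$. In any subgraph of $G$, define the \emph{excess} of a vertex $y\in W$ to be $\deg_W(y)-(k-2)\deg_U(y)$.

\begin{obs}\label{facts}
The following statements hold.
\begin{enumerate}[(1)]
\item For each $x\in U$, the number $w-(k-2)d(x)$ is a positive multiple of $k-1$.
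\item $k$ divides $(k-2)m$, and either $m=0$ or $m\ge k$.
\item Every excess in $G$ is $0$. Removing a block of type $j$ through $y$ changes the excess of $y$ by $(k-1)(j-1)$.
\end{enumerate}
\end{obs}

\begin{proof}
Statement (1) holds because $d(x)<u$ and $k-1$ divides $w+d(x)$. The graph $G$ has $m+kuw/2$ edges, and this is a multiple of $\binom k2$. So $k$ divides $2m$, and hence $(k-2)m$. If $0<m<u/2$, then $L$ has an isolated vertex. In that case $k-1$ divides $w$, and therefore every $d(x)$, which forces $m\ge\binom k2\ge k$. This proves (2). For (3), a block of type $j$ through $y$ has $j$ points in $U$ and $k-1-j$ further points in $W$.
\end{proof}

By (3), every vertex of $W$ must lie in as many blocks of type $0$ as of type $2$, unless higher types are used. So blocks of type $0$ are plentiful only when $L$ is dense, and we treat two cases. Fix $\beta>0$ sufficiently small in terms of $k$, and let $v$ be large in terms of $\beta$.

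\subsection{Proofs -- dense leaves}

Here one difficulty remains: a vertex $x$ with $d(x)$ close to $u$ has almost no room for blocks of type $1$. Such a vertex lies in many triangles of $L$, and we use these to make room.

\begin{proof}[Proof of Theorem \ref{graph} when $m\ge\beta^3u^2$]
We assign a number $z(S)$ to each clique $S$ of $L$ with $0\le|S|\le k$. Every $k$-clique of $G$ with trace $S$ gets weight $z(S)/\binom{w}{k-|S|}$.

For $|S|\ge3$ put $z(S)=u^{2-|S|}/4$. For an edge $S$ of $L$ put $z(S)=1-\sum_{S'\supsetneq S}z(S')$. Then each edge of $L$ has total weight $1$, and $1\ge z(S)\ge1-\frac14\sum_{i\ge1}1/i!>\frac12$.

For $x\in U$ define $z(\{x\})$ by
\[
(k-1)z(\{x\})=w-\sum_{S\ni x,\ |S|\ge2}(k-|S|)z(S).
\]
Then each edge between $U$ and $W$ has total weight $1$. Note that $\sum_{S\ni x}(|S|-1)z(S)=d(x)$ and $k-j=(k-2)(j-1)-(k-1)(j-2)$. Hence
\begin{align*}
(k-1)z(\{x\})&=w-(k-2)d(x)+(k-1)\sum_{S\ni x,\ |S|\ge3}(|S|-2)z(S)\\
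&\ge u-d(x)+\frac{\tau(x)}{2u},
\end{align*}
where $\tau(x)$ is the number of triangles of $L$ through $x$. At most $u(u-d(x))$ edges of $L$ have an end outside the neighbourhood of $x$, so $\tau(x)\ge m-u(u-d(x))$. Therefore
\[
\frac{m}{2u}\le(k-1)z(\{x\})\le w .
\]

All the edges inside $W$ receive the same weight, and we choose $z(\emptyset)$ to make it $1$. Apply Observation \ref{facts}(3) to the weighted cliques and sum over $y\in W$. This gives
\[
k\,z(\emptyset)=\sum_{|S|\ge2}(k-|S|)(|S|-1)z(S).
\]
The right-hand side is at least $m/2$, and it is $O(u^2)$.

Thus every clique has weight of order $v^{2-k}$, with constants depending only on $k$ and $\beta$. Any $h$ vertices have at least $w-h$ common neighbours, so Theorem \ref{Kfrac} applies.
\end{proof}

\subsection{Proofs -- sparse leaves}

Now we choose the blocks of types $2$ and $0$ ourselves. The next construction groups them so that the excesses are preserved.

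\begin{construction}[Gadget]\label{gadget}
Let $e_1,\dots,e_b$ be edges of $L$, where $b\ge k$ and $k$ divides $(k-2)b$. Let $y_1,\dots,y_{(k-2)b}$ be distinct points of $W$. The gadget on these edges and points consists of
\begin{itemize}
\item the \emph{rows} $e_i\cup\{y_j: j\equiv i \pmod b\}$ for $1\le i\le b$, and
\item the \emph{columns} $\{y_{ck+1},\dots,y_{ck+k}\}$ for $0\le c<(k-2)b/k$.
\end{itemize}
\end{construction}

Since $b\ge k$, a row and a column share at most one point, so the gadget covers no pair twice. Each $y_j$ lies in one row, of type $2$, and one column, of type $0$. Hence removing the gadget changes no excess.

At a vertex of large degree in $L$, the rows may occupy almost all of $W$, so they cannot be chosen greedily. We place them by the following variant of the packing argument of Sauer and Spencer \cite{SS}.

\begin{lemma}\label{place}
Let $\Gamma$ be a graph of maximum degree at most $\Delta$. Let $Z_1,\dots,Z_p$ be disjoint sets of its vertices, each of size greater than $K(2\Delta+1)$. Consider a set of \emph{slots}, divided into classes $\Sigma_1,\dots,\Sigma_p$ with $|\Sigma_i|=|Z_i|$, and also divided into \emph{bundles} of size at most $K$. A slot may have an \emph{anchor}, which is a vertex of $\Gamma$ outside all the $Z_i$. Suppose that no vertex anchors more than $K$ slots.

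Then the slots can be filled, using bijections $\Sigma_i\to Z_i$, so that no edge of $\Gamma$ joins two vertices in one bundle, or joins a vertex to the anchor of its slot.
\end{lemma}

\begin{proof}
Choose the bijections with as few violations as possible, and suppose that a slot $a$, filled by $y$, takes part in a violation. We look for a slot $a'$ in the same class and in another bundle, filled by $y'$ say, such that
\begin{itemize}
\item $y'$ is adjacent in $\Gamma$ neither to the anchor of $a$ nor to another vertex in the bundle of $a$;
\item $y$ is adjacent in $\Gamma$ neither to the anchor of $a'$ nor to another vertex in the bundle of $a'$.
\end{itemize}
The first condition excludes at most $K\Delta$ slots. So does the second, since each neighbour of $y$ excludes at most $K$. Hence $a'$ exists. After we exchange $y$ and $y'$, neither slot takes part in a violation, which contradicts minimality.
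\end{proof}

\begin{proof}[Proof of Theorem \ref{graph} when $m<\beta^3u^2$]
Let $X=\{x\in U:d(x)>\beta u\}$, so that $|X|\le2\beta^2u$. We first split the edges of $L$ into batches.

For each $x\in X$, group the edges from $x$ to $U\setminus X$ into \emph{star batches} of $k$ edges, leaving fewer than $k$ of them. Let $R$ be the set of all edges of $L$ outside the star batches. If $0<|R|<k$, then a star batch exists by Observation \ref{facts}(2), and we move its edges to $R$. Split $R$ into \emph{ordinary batches} of size $k$, allowing one of them to have size between $k$ and $2k-1$.

By Observation \ref{facts}(2), each batch size $b$ satisfies $k\mid(k-2)b$. A vertex of $X$ lies on at most $|X|+2k\le\beta u$ edges of $R$, and any other vertex of $U$ lies on at most $\beta u$ edges of $L$. At each moment, let $\Gamma$ be the graph of those pairs meeting $W$ which are covered by the blocks chosen so far.

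\medskip\noindent\emph{Step 1: the ordinary batches.}
We give these batches their gadgets one after another, and never use a point of $W$ which is already in at least $\beta u$ gadgets. At most $km/(\beta u)\le k\beta^2u$ points are excluded by this rule. It keeps the maximum degree of $\Gamma$ below $3k\beta u$ throughout the step.

A batch has at most $4k$ endpoints and needs at most $2k^2$ points of $W$. Choose these one at a time, avoiding the points already chosen for the batch, their $\Gamma$-neighbours, and the $\Gamma$-neighbours of the endpoints. Only $O(\beta u)$ points are excluded in all, so this is possible.

\medskip\noindent\emph{Step 2: the vertices of $X$.}
We take the vertices $x\in X$ in turn and cover all remaining edges at $x$. Each turn will add at most two blocks through any point of $W$. The blocks through a vertex of $U\setminus X$ will all be rows. Hence every vertex outside $X$ keeps $\Gamma$-degree at most $\Delta=4k\beta u$.

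Let $Z$ be the set of those $y\in W$ for which $xy$ is still uncovered. Only Step 1 has covered such pairs, so $|Z|\ge w-k\beta u$. For each star batch at $x$, form a bundle of $k(k-2)$ slots for the points of its gadget. Anchor the slots of the row of $xx'$ at $x'$. Add
\[
\frac{w-(k-2)d(x)}{k-1}
\]
bundles of $k-1$ slots without anchors. This number is an integer by Observation \ref{facts}(1), and the total number of slots is exactly $|Z|$.

Apply Lemma \ref{place} to $\Gamma-X$, with one class and $K=k^2$. The bundles of the first kind give gadgets for the star batches. Each bundle of the second kind gives a block of type $1$ together with $x$. These blocks cover all remaining edges at $x$, and no pair is covered twice.

\medskip\noindent\emph{Step 3: completion.}
Let $G'$ be the graph of the uncovered edges. The vertices of $X$ are isolated in $G'$, and $G'$ has no edge inside $U$. We apply Theorem \ref{Kpart} with $V_1=U\setminus X$, $V_2=W$ and $H=K_k$, whose classes have sizes $1$ and $k-1$. Every vertex lies in at most $\Delta$ allowed non-edges.

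It remains to check $H$-divisibility. The degree of each $x\in V_1$ is a multiple of $k-1$. We have removed only gadgets and blocks of type $1$, so every excess is still $0$. Thus the degree vector of each $y\in W$ is a multiple of $(1,k-2)$. Summing these two facts shows that the numbers of edges between $V_1$ and $W$ and inside $W$ form an integer multiple of $\bigl(k-1,\binom{k-1}{2}\bigr)$. Hence $G'$ has a decomposition, and so does $G$.
\end{proof}

\section{Related results and open problems}

We now carry the method over to two neighbouring problems.

\subsection{Latin squares}

Partial Latin squares of the same order are \emph{mutually orthogonal} if they have the same filled cells and, when any two of them are superimposed, no ordered pair of symbols appears twice. Lindner \cite{LindnerOLS} showed that such squares embed in finite mutually orthogonal Latin squares. Donovan and Yaz\i c\i\ \cite{DY} obtained a polynomial order for pairs, and Barber, K\"uhn, Lo, Osthus and Taylor \cite{BKLOT} a linear order in general. The exact bound was known for one square \cite{Evans} and for a pair of complete squares \cite{HZ}.

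\begin{proof}[Proof of Theorem \ref{mols}]
Put $k=r+2$. The rows, the columns and the $r$ symbol sets form the parts of a complete $k$-partite graph, and the filled cells correspond to edge-disjoint $k$-cliques, which we again call blocks. Let the parts of the target be $V_i=U_i\cup W_i$, with $|V_i|=N$ and $|U_i|=n$. Write $U=\bigcup U_i$ and $W=\bigcup W_i$.

If the given squares are complete and $N>n$, then each of the $N$ blocks through a point of $W$ has at most one point in $U$. So $N\ge(k-1)n$, and the bound is best possible.

For the embedding we may enlarge the $U_i$ so that $n=\lfloor N/(k-1)\rfloor$. In this proof we write
\[
w=|W_i|=(k-2)n+s,\qquad 0\le s\le k-2 .
\]
We must decompose the graph $G$ of the uncovered edges. It is balanced, and it remains so when blocks are removed. In $L=G[U]$, each vertex $x$ has the same number $d(x)$ of neighbours in every other part, and any two parts are joined by the same number $m$ of edges. Again fix $\beta>0$ small in terms of $k$, and let $N$ be large.

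\medskip\noindent\textbf{The dense case: $m\ge\beta^3n^2$.}
Give each $k$-clique with trace $S$ the weight $z(S)/w^{k-|S|}$, where $z$ is defined on the cliques of $L$ as follows. For $|S|\ge3$ put $z(S)=2^{-k}n^{2-|S|}$. Then choose $z$ on the edges, the vertices and the empty set, in this order, so that
\[
\sum_{S\supseteq xx'}z(S)=1,\qquad \sum_{S\ni x}z(S)=w+d(x),\qquad \sum_Sz(S)=w^2+2nw+m .
\]
Each edge of $L$ has total weight $1$. The sets $S$ which contain $x$ and miss another part $U_b$ have total $w+d(x)-d(x)=w$. The sets which miss both $U_a$ and $U_b$ have total $w^2+2nw+m-2(nw+m)+m=w^2$. Hence every edge of $G$ has total weight $1$.

On the edges of $L$ we have $\frac12\le z\le1$. The vertex $x$ lies in $\tau(x)\ge m-2n(n-d(x))$ triangles of $L$. Since $\sum_{S\ni x}(|S|-1)z(S)=(k-1)d(x)$, we get
\begin{align*}
z(\{x\})&=w-(k-2)d(x)+\sum_{S\ni x,\ |S|\ge3}(|S|-2)z(S)\\
&\ge n-d(x)+\frac{\tau(x)}{2^kn}\ \ge\ \frac{m}{2^kn}.
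\end{align*}
Moreover $\sum_S|S|z(S)=k(nw+m)$ and $\sum_S\binom{|S|}{2}z(S)=\binom k2m$. These give $\sum_S(k-|S|)(1-|S|)z(S)=ksw$, that is,
\[
k\,z(\emptyset)=ksw+\sum_{|S|\ge2}(k-|S|)(|S|-1)z(S)\ge m/2 .
\]
Also $z(\{x\})=O(n)$ and $z(\emptyset)=O(n^2)$. So all weights have order $N^{2-k}$. Every vertex outside $V_i$ is adjacent to all of $W_i$, and Theorem \ref{Kfrac}(b) applies.

\medskip\noindent\textbf{The sparse case: $m<\beta^3n^2$.}
Let $X=\{x\in U:d(x)>\beta n\}$, so that $|X|\le km/(\beta n)\le k\beta^2n$. As before, $\Gamma$ is the graph of the pairs meeting $W$ which are covered by the blocks chosen so far.

\medskip\noindent\emph{Step 1: the vertices of $X$.}
Take the vertices $x\in X$ in turn, and let $x\in U_i$. For $b\ne i$ let $Z_b$ consist of those $y\in W_b$ for which $xy$ is uncovered. For each uncovered edge $xx'$ of $L$, with $x'\in U_j$ say, form a bundle with one slot in each class $b\notin\{i,j\}$, and anchor these slots at $x'$. Add $w-(k-2)d(x)$ bundles with one slot in each class $b\ne i$.

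Exactly $(k-2)d(x)$ edges of $L$ at $x$ miss $U_b$. Those covered earlier have each used one point of $W_b$. Hence class $b$ has exactly $|Z_b|\ge w-|X|$ slots. Each turn adds at most one block through any vertex other than $x$, so the vertices not yet treated have $\Gamma$-degree at most $k|X|$. Lemma \ref{place}, applied to $\Gamma$ without the treated vertices, gives blocks of types $2$ and $1$ which cover all remaining edges at $x$.

\medskip\noindent\emph{Step 2: the other edges of $L$.}
Cover these greedily by blocks of type $2$, using no point of $W$ more than $\Lambda=\lceil k^2m/n\rceil$ times in this step. The restriction excludes at most $n/2$ points of each $W_b$. All $\Gamma$-degrees outside $X$ remain $O(\beta n)$, so the greedy choice succeeds.

\medskip\noindent\emph{Step 3: the blocks of type $0$.}
For $y\in W$ let $f(y)$ be $s$ plus the number of blocks of type $2$ through $y$. We choose blocks of type $0$ so that each $y$ lies in exactly $f(y)$ of them. Put $\Delta=|X|+\Lambda+k$. Then $f\le\Delta$, the $\Gamma$-degrees in $W$ are at most $k\Delta$, and for every $a$,
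\[
\sum_{y\in W_a}f(y)=F:=\binom{k-1}{2}m+sw .
\]

Suppose first that $s\ge1$ or $m>32k^4$. Since $\Delta\le2k^2m/(\beta n)+2k$ and $m<\beta^3n^2$, we have
\[
2k^2\Delta^2\le16k^6\beta m+16k^4\le m/2+16k^4<F .
\]
Consider lists of $F$ sets, each with one point in every $W_a$, in which each $y$ occurs $f(y)$ times. Call an occurrence of a pair in a listed set \emph{bad} if the pair lies in $\Gamma$ or occurs in another member of the list. Take a list with as few bad occurrences as possible. Let $\Gamma'$ consist of $\Gamma[W]$ and all the pairs in listed sets. Its maximum degree is at most $2k\Delta$.

Suppose that a member $C$ has a bad pair containing $y\in W_a$. We look for a member $C'$, with point $y'$ in $W_a$, such that $y'$ has no $\Gamma'$-neighbour in $C\setminus\{y\}$ and $y$ has none in $C'\setminus\{y'\}$. These conditions exclude at most $k\cdot2k\Delta\cdot\Delta<F$ members, so $C'$ exists. Exchanging $y$ and $y'$ reduces the number of bad occurrences, a contradiction. Hence the list gives the required blocks.

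Now suppose that $s=0$ and $m\le32k^4$. If $m=0$ there is nothing to do. Otherwise $X=\emptyset$ and $\Lambda=1$, so the blocks of type $2$ are pairwise disjoint in $W$. Form a bipartite graph by joining each of them to the indices $a$ for which it meets $W_a$. The indices have degree $F$, and the blocks have degree $k-2\le F$. By K\H{o}nig's theorem this graph has a proper edge colouring with $F$ colours. Each colour selects one point in every $W_a$, from $k$ different blocks. The resulting $F$ sets are the required blocks.

\medskip\noindent\emph{Step 4: equalising the parts.}
The number of uncovered edges between $U_i$ and $W_b$ does not depend on $b\ne i$. It equals
\[
m_i=\sum_{x\in U_i\setminus X}\bigl(w-(k-2)d(x)\bigr).
\]
The same sum over all of $U_i$ does not depend on $i$, so the $m_i$ differ by at most $|X|w$. We make them equal, to $m^*$ say, by adding $O(\beta^2n^2)$ blocks of type $1$ outside $X$. Choose these greedily, avoiding any point already used at least $\beta n$ times in this step. This excludes $O(\beta n)$ points, and all $\Gamma$-degrees outside $X$ remain $O(\beta n)$.

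\medskip\noindent\emph{Step 5: completion.}
Apply Theorem \ref{Kpart} to the graph of uncovered edges, with the $2k$ classes $U_i\setminus X$ and $W_i$. Let $H$ be a disjoint union of $k$-cliques $H_1,\dots,H_k$, where $H_i$ has one vertex in the class of $U_i\setminus X$ and one in the class of each $W_b$ with $b\ne i$. Every vertex lies in $O(\beta n)$ allowed non-edges, so we only need $H$-divisibility.

A vertex of $U_i\setminus X$ has equal degrees to all $W_b$ with $b\ne i$, as required. For $y\in W_a$, let $c(y)$ be its degree to each other part $V_b$, and let $g_i(y)$ be its degree to $U_i$. The quantity $c(y)-\sum_ig_i(y)$ was initially $s$, and each block of type $j$ through $y$ changed it by $j-1$. By the choice of $f$ it is now $0$. So the degree of $y$ to $W_b$ is $\sum_{i\notin\{a,b\}}g_i(y)$. Thus the degree vector of $y$ is the combination, with coefficients $g_i(y)$, of the degree vectors of the corresponding vertices of the cliques $H_i$, $i\ne a$.

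Summing over $y$, there are $(k-2)m^*$ edges between $W_a$ and $W_b$. So the degree vector of the empty set is $m^*$ times that in $H$, and the proof is complete.
\end{proof}

\subsection{Quadruple systems}

The admissible orders for $S(3,4,v)$ are $v\equiv2,4\pmod6$. Here the rare blocks are those of type $1$, and they have to satisfy a parity condition as well as a degree condition.

\begin{proof}[Proof of Theorem \ref{sqs}]
Necessity is Proposition \ref{lower}. By Theorem \ref{allt} we may assume that $\sigma=w-u$ satisfies $0\le\sigma=o(v)$. The numbers $u$, $w$ and $\sigma$ are even. If $u\equiv v\pmod 3$ then $6\mid w$, and otherwise $6\mid\sigma$.

We claim that there are linear triple systems $\mathcal T_x$ on $W$, one for each $x\in U$, such that
\begin{enumerate}[(i)]
\item every point of $W$ lies in exactly $\sigma/2$ triples of each $\mathcal T_x$;
\item no triple belongs to two of the systems;
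\item for each pair $yy'$ in $W$, the total number $\mu(yy')$ of triples containing it is even and at most $102\sigma$.
\end{enumerate}
For $\sigma=0$ we take them empty, so let $\sigma>0$.

\medskip\noindent\emph{The case $6\mid\sigma$.}
Identify $W$ with $\mathbb Z_w$, put $M=\lfloor w/13\rfloor$, and split $U$ into pairs. For each pair $\{x,x'\}$ we perform $\sigma/6$ rounds. In a round we choose integers $a\in(M,2M]$ and $b\in(3M,4M]$. We put all translates of $\{0,a,a+b\}$ in $\mathcal T_x$, and all translates of $\{0,b,a+b\}$ in $\mathcal T_{x'}$. These two families are disjoint and $3$-regular, and each covers the pairs with difference $a$, $b$ or $a+b$ exactly once.

We require that $(a,b)$ is new, and that none of the differences $a$, $b$, $a+b$ has been used for $\{x,x'\}$ before, or has already been used $10\sigma$ times in total. At most $\sigma/2+u/40$ differences are forbidden. The ranges of $a$, $b$ and $a+b$ are disjoint, so each forbidden difference excludes at most $M$ choices. At most $u\sigma/12=o(M^2)$ choices are not new. Hence one of the $M^2$ choices is available, and (i)--(iii) follow.

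\medskip\noindent\emph{The case $6\mid w$.}
Put $q=w/3$, which is even, and identify $W$ with $\mathbb Z_q\times\{0,1,2\}$. A \emph{cell} $(a,b)\in\mathbb Z_q^2$ defines the partition of $W$ into the triples
\[
\{(i,0),\,(i+a,1),\,(i+b,2)\},\qquad i\in\mathbb Z_q .
\]
Call a set of cells a \emph{line} if it is given by fixing $a$, $b$ or $b-a$. The cells whose partitions cover a given pair of points in different layers form a line. Every line meets each translate of the patterns
\[
Q_4=\{0,q/2\}^2,\qquad Q_6=\{\pm(1,0),\pm(0,1),\pm(1,1)\}
\]
in $0$ or $2$ cells.

Split $U$ into groups of sizes $4$ and $6$, and perform $\sigma/2$ rounds for each group. In a round we choose a translate of the pattern of the same size as the group. Each member $x$ of the group receives one of its cells, and we add the corresponding partition to $\mathcal T_x$.

We require that the cells are new and lie on no forbidden line. A line is forbidden if it contains an earlier cell of this group, or at least $100\sigma$ earlier cells in total. In each of the three directions, at most $3\sigma+3q/200$ lines are forbidden. So a uniformly random translate fails with probability at most
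\[
6\left(\frac{9\sigma}{q}+\frac{9}{200}+\frac{u\sigma}{2q^2}\right)<1 .
\]
Again (i)--(iii) follow, and the claim is proved.

\medskip
Add the blocks $\{x\}\cup T$, for $x\in U$ and $T\in\mathcal T_x$, to the given $S(3,4,u)$. By linearity and (ii), no triple is covered twice. Let $G_1$ consist of the uncovered triples which meet $U$. We apply Theorem \ref{Kpart} to $G_1$, with classes $U$ and $W$, taking for $H$ the complete $3$-graph on two classes of size $2$. Every pair lies in $o(v)$ allowed non-edges.

By (i), for $x\in U$ and $y\in W$ there are $w-1-\sigma=u-1$ points $y'\in W$ with $xyy'\in G_1$. This gives the following degree vectors, whose coordinates count the edges with two points and with one point in $U$, respectively.
\[
\begin{array}{c|c|c}
\text{set}&\text{in }H&\text{in }G_1\\ \hline
\emptyset&(2,2)&\bigl(\binom u2w,\ \binom u2w\bigr)\\
x&(2,1)&\bigl((u-1)w,\ (u-1)w/2\bigr)\\
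y&(1,2)&\bigl(\binom u2,\ u(u-1)\bigr)\\
xx'&(2,0)&(w,\ 0)\\
xy&(1,1)&(u-1,\ u-1)\\
yy'&(0,2)&(0,\ u-\mu(yy'))
\end{array}
\]
Since $u$, $w$ and $\mu(yy')$ are even, $G_1$ is $H$-divisible. So it decomposes into blocks of type $2$.

The triples which are still uncovered lie in $W$. They form the leave of a partial $(3,4)$-system in $V$, so they form a divisible $3$-graph. By (iii), each pair in $W$ lies in $o(v)$ covered triples of $W$. Theorem \ref{Kpart}, with a single class, completes the system.
\end{proof}

\subsection{Further remarks and open problems}

Our results have two limitations. They need large orders, and for $t\ge3$ our answer to Problem \ref{P1} is only asymptotic. For $t\ge3$ the inequality of Proposition \ref{lower} is in fact not always sufficient.

\begin{obs}
If $u\equiv17\pmod{60}$, then $u$ and $v=3u-1$ are admissible for $t=3$, $k=5$, and they give equality in Proposition \ref{lower}. However, no $S(3,5,u)$ embeds in an $S(3,5,v)$.
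\end{obs}

\begin{proof}
Admissibility and equality are direct computations. In an embedding, equality would force every block through a point of $U$ and a point of $W$ to contain a second point of $U$. The blocks through two fixed points of $W$ would then split $U$ into pairs. But $u$ is odd.
\end{proof}

It seems plausible that such obstructions cost only a bounded number of points.

\begin{problem}
Can the term $v^{1-\delta}$ in Theorem \ref{allt} be replaced by a constant depending on $k$ and $t$? Does every partial $(3,4)$-system on $v/2$ points embed in an $S(3,4,v)$, for large admissible $v$?
\end{problem}

The value of $v_0$ in Theorem \ref{main} comes from Keevash's theorems and is very large, whereas the theorem of Bryant and Horsley has no exceptions.

\begin{problem}
Does Theorem \ref{main} hold for every admissible $v$ when $k=4$?
\end{problem}

Finally we return to the spreading property of \cite{BN}. Horsley and Webb \cite{HW} showed that a linear triple system can be embedded without creating new nontrivial proper subsystems.

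\begin{problem}
Can the embedding in Theorem \ref{main} be chosen so that every proper subsystem with more than one block lies inside the original point set?
\end{problem}

\end{document}
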